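\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\A{\mathcal{A}}
\def\D{\mathcal{D}}
\def\H{\mathcal{H}}
\def\M{\mathcal{M}}
\def\bF{\bar F}
\def\Ker{\operatorname{Ker}}
\def\Tor{\operatorname{Tor}}
\def\Ext{\operatorname{Ext}}
\def\supp{\operatorname{supp}}
\newcommand{\lv}[1]{\langle #1\rangle}

\begin{document}

\title[Homology cylinders modulo the Milnor filtration]
{The homology cobordism group of homology cylinders modulo its Milnor filtration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Milnor invariants and Johnson homomorphisms define a descending filtration of the homology cobordism group of homology cylinders. We determine the quotient by the intersection of this filtration. First, we give a presentation of the quotient and show that it acts on a finite-dimensional CAT(0) cube complex, with one orbit of vertices and with the mapping class group as a vertex stabilizer. Second, we show that each of its congruence subgroups of level at least three is a semidirect product of a right-angled Artin group with the corresponding subgroup of the mapping class group. It follows that the pure braid group is a retract of the string link concordance group, that the Torelli group is a retract of the homology cobordism group of homologically trivial cylinders, and that every rational cohomology class of the mapping class group extends to homology cylinders.
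\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Homology cylinders over a surface form a group $\H$ under homology cobordism, and this group contains the mapping class group $\M$. For a planar surface, $\H$ is the concordance group of framed string links in homology balls and $\M$ is the framed pure braid group. In this paper we determine the quotient of $\H$ which is seen by Milnor invariants and Johnson homomorphisms, and we show that $\M$ is virtually a retract of $\H$. All surfaces and 3-manifolds are oriented. It makes no difference whether cobordisms are smooth or topological.

Throughout, $\Sigma=\Sigma_{g,n}$ is a compact connected surface of genus $g$ with $n\geq1$ boundary components and $\chi(\Sigma)<0$. We put $F=\pi_1\Sigma$ and write $\gamma_qG$ for the lower central series of a group $G$.

Garoufalidis and Levine \cite{GL,Lev} introduced $\H$ and extended the Johnson filtration to it. Song \cite{Song} combined the Johnson homomorphisms with Milnor's invariants into extended Milnor invariants $\tilde\mu_q$, defined for all $(g,n)$. Their kernels $\H(q)$ form a filtration of $\H$ by normal subgroups. We study
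\[
\A=\H/\H(\infty),\qquad\text{where }\H(\infty)=\bigcap_q\H(q).
\]
The individual quotients $\H/\H(q)$ are well understood \cite{Orr,HL,GL,Song,Song2}. They describe a completion of $\A$, but not the discrete group $\A$ itself. For $n=1$, work of Sakasai \cite{Sak} and of Ionin, Ivanov, Kuzminskiy and Mikhailov \cite{IIKM} identifies $\A$ with the group of automorphisms of the acyclic closure of $F$ that fix the boundary word. Abelian quotients of $\H$ and of its subgroups were found by Morita \cite{Mor}, by Cha, Friedl and Kim \cite{CFK}, and by Massuyeau and Sakasai \cite{MS}. Several particular homomorphisms on $\M$ are known to extend to $\H$, such as the Gassner representation \cite{LD,KLW}. Kuzbary \cite{Kuz} showed that the string link concordance group stays nonabelian when the pure braids are killed. To our knowledge, neither a presentation of $\A$ nor a general extension theorem was known.

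\subsection{A presentation and a cube complex}

Call a homology cylinder \emph{reduced} if its fundamental group is residually nilpotent. Call it \emph{prime} if it is reduced, is not a mapping class, and cannot be obtained by stacking two cylinders neither of which is a mapping class. A cylinder is \emph{trivial outside} a subsurface $P$ if it is obtained from the identity cylinder by replacing $P\times I$ with a homology cylinder over $P$.

\begin{theorem}\label{thm:cube}
The group $\A$ acts on a CAT\textup{(0)} cube complex of dimension at most $2g+n-2$. The action is transitive on vertices, and $\M$ is the stabilizer of a vertex. Moreover, $\A$ is generated by $\M$ and the prime cylinders, subject only to the relations of $\M$ and the following:
\begin{enumerate}
\item[(R1)] for $\varphi,\varphi'\in\M$, the word $\varphi\cdot N\cdot\varphi'$ equals the prime cylinder obtained by changing the markings of $N$ accordingly;
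\item[(R2)] $N\cdot(-N)=1$;
\item[(R3)] $N\cdot N'=N'\cdot N$ if $N$ and $N'$ are trivial outside disjoint subsurfaces.
\end{enumerate}
\end{theorem}

Thus every relation among the Milnor invariants of prime cylinders follows from the visible ones.

\subsection{Retractions onto mapping class groups}

Let $\H\lv\ell$, $\A\lv\ell$ and $\M\lv\ell$ be the subgroups which act trivially on $H_1(\Sigma;\Z/\ell)$. They have finite index, and for $g=0$ they are the whole groups. Each prime cylinder has a canonical \emph{support}, a connected subsurface of negative Euler characteristic (Lemma~\ref{lem:guts}).

\begin{theorem}\label{thm:retract}
For every $\ell\geq3$ there is a homomorphism $r\colon\H\lv\ell\to\M\lv\ell$ which is the identity on $\M\lv\ell$, kills $\H(\infty)$, and satisfies $r(M)\equiv M$ modulo $\H(2)$. It induces an isomorphism
\[
\A\lv\ell\cong A_\Lambda\rtimes\M\lv\ell ,
\]
where $A_\Lambda$ is a right-angled Artin group. The vertices of the graph $\Lambda$ are the pairs $\{N,-N\}$ of prime cylinders in the kernel of $r$, and two vertices are joined when their supports are disjoint up to isotopy.
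\end{theorem}

\begin{corollary}\label{cor:main}
\leavevmode
\begin{enumerate}
\item For every $m\geq2$, the pure braid group on $m$ strands is a retract of the concordance group of $m$-component string links, in $D^2\times I$ or in homology balls.
\item The Torelli group of $\Sigma_{g,1}$ is a retract of the homology cobordism group of the homology cylinders which act trivially on $H_1(\Sigma_{g,1})$.
\item The restriction $H^*(\H;\Q)\to H^*(\M;\Q)$ is surjective in every degree.
\item The group $\A$ has finite virtual cohomological dimension.
\item Modulo string links with vanishing Milnor invariants, the concordance group of 2-component string links is the direct product of $\Z$ and a free group.
\end{enumerate}
\end{corollary}

By (1) and (2), \emph{every} representation, quasimorphism and cohomology class of a pure braid group or a Torelli group extends to the corresponding cobordism group. We do not determine $\H(\infty)$ itself, and we do not know whether the level structure is necessary in positive genus.

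The proofs use the recent solution of the parafree conjecture, by Tursunbaev and Ignatev \cite{TI} and by Ionin, Ivanov, Kuzminskiy and Mikhailov \cite{IIKM}. Our main algebraic result is a correspondence between parafree subgroups and torsion submodules of a permutation module (Theorem~\ref{thm:galois}). It shows that two parafree overgroups of $F$ in its pronilpotent completion generate an amalgamated product. The operators in its proof play the part that Seifert operators play in the theory of link modules \cite{Sh}. Our construction of 3-manifolds adapts the virtual fibering method of Agol \cite{Ag} and Kielak \cite{Kie}. A unique factorization theorem for isotopy classes of 2-string links was proved by Blair, Burke and Koytcheff \cite{BBK}. The difficulty here is that we must factor concordance classes.

Section~\ref{sec:prelim} contains definitions and the facts we need about parafree groups. Section~\ref{sec:galois} proves the correspondence. In Section~\ref{sec:reduced} we represent each element of $\A$ by a reduced cylinder. Theorem~\ref{thm:cube} is proved in Section~\ref{sec:cube}, and Theorem~\ref{thm:retract} and Corollary~\ref{cor:main} in Section~\ref{sec:retract}.

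\section{Homology cylinders and parafree groups}\label{sec:prelim}

\subsection{Homology cylinders and extended Milnor invariants}

Let $S=\Sigma\cup_\partial(-\Sigma)$. A \emph{homology cylinder} is a compact 3-manifold $M$ with an orientation-preserving homeomorphism $i_+\cup i_-\colon S\to\partial M$ such that the \emph{markings} $i_\pm$ are homology equivalences. We call $i_\pm(\Sigma)$ the \emph{ends} of $M$. When convenient we thicken their common boundary to annuli, the \emph{sutures}. The cylinder $M\cdot N$ is obtained by gluing the second end of $M$ to the first end of $N$. The inverse $-M$ has the opposite orientation and the markings exchanged. Mapping classes are the \emph{product} cylinders, those homeomorphic to $\Sigma\times I$ as sutured manifolds.

Let $\bF=\varprojlim F/\gamma_qF$, with the basepoint on $\partial\Sigma$. By Stallings' theorem \cite{St}, there is a unique homomorphism $\pi_1M\to\bF$ whose composite with $(i_+)_*$ is the inclusion of $F$. Its kernel is $\bigcap_q\gamma_q\pi_1M$, and both ends of $M$ are incompressible. Write
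\[
\rho_M\colon\pi_1S\to\pi_1M\to\bF .
\]
The restriction of $\rho_M$ to the second end extends to an automorphism $\eta(M)$ of $\bF$, and $\eta$ is an action of $\A$.

The invariants $\tilde\mu_q(M)$ are the values of $\rho_M$, modulo $\gamma_q$, on loops which generate $\pi_1S$ together with $i_+(F)$. They form a crossed homomorphism \cite[Section~3]{Song}. Hence
\begin{equation}\label{eq:rho}
M\text{ and }M'\text{ have the same image in }\A\iff\rho_M=\rho_{M'}.
\end{equation}
Similarly, $M\equiv M'$ modulo $\H(2)$ if and only if $H_1(S)\to H_1(M)$ and $H_1(S)\to H_1(M')$ have the same kernel.

\subsection{Full subgroups}

Let $b=2g+n-1$ be the rank of $F$. Call a subgroup $G\leq\bF$ \emph{full} if it is finitely generated and $H_1(G)\to F/\gamma_2F$ is an isomorphism. Then $G/\gamma_qG$ is generated by $b$ elements and maps onto $F/\gamma_qF$, so this map is an isomorphism. Thus $G$ is parafree. The image of $\pi_1M$ is full for every homology cylinder $M$.

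For groups $A\leq G$ and a commutative ring $R$, put
\[
T_R(G,A)=\Ker\{R[G/A]\to R\},
\]
so that $H_{i+1}(G,A;-)=\Tor_i^{RG}(-,T_R(G,A))$. The group $\bF$ is bi-orderable. For a field $k$ and $G\leq\bF$, let $k((G))$ be the Malcev--Neumann division ring of series with well-ordered support. The division closure of $kG$ in it is the Hughes-free, or Linnell, division ring, so the two rings give the same ranks. For $\phi\colon U\to\Z$, the \emph{Novikov ring} of $\phi$ consists of the series over $\Q$ with finite support in each set $\{\phi\leq c\}$.

We use the following results. In each of them, $G$ is a nontrivial finitely generated subgroup of $\bF$.
\begin{enumerate}
\item[(F1)] \cite[Theorem~B, Corollary~B.2, Lemma~2.1]{IIKM} The group $G$ has a finite classifying space and cohomological dimension at most two, and it is virtually compact special. Centralizers of nontrivial elements are cyclic. If $G$ is parafree, then $H_2(G)=0$.
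\item[(F2)] \cite[Proposition~3.3]{IIKM} If $1\neq A\leq G$ is finitely generated and the map $H_1(A;\FF_2((G)))\to H_1(G;\FF_2((G)))$ is an isomorphism, then $T_\Z(G,A)$ has projective dimension at most one.
\item[(F3)] \cite[Corollary~1.3]{JZ} The rank over $k((G))$ of a matrix over $kG$ is at least the rank of its augmentation. So if $C$ is a finite free $kG$-complex and $H_i(k\otimes_{kG}C)=0$, then $H_i(k((G))\otimes_{kG}C)=0$.
\item[(F4)] \cite[Theorem~5.2]{Kie} If a finite free $\Q G$-complex is acyclic over $\Q((G))$, then there are a finite index subgroup $U$ and an epimorphism $\phi\colon U\to\Z$ such that the complex is acyclic over the Novikov rings of $\phi$ and $-\phi$. Kielak's theorem applies because $G$ is virtually RFRS, by (F1).
\end{enumerate}

\begin{lemma}\label{lem:square}
Let $A\leq G$ be full. Then $T_\Z(G,A)$ is the cokernel of an injective square matrix over $\Z G$ whose augmentation is invertible. For every field $k$, this matrix and its adjoint are invertible over $k((G))$.
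\end{lemma}

\begin{proof}
By (F1), $H_*(G,A)=0$. By (F3) and (F2), $T_\Z(G,A)$ has projective dimension at most one. It is the only homology of the finite free complex $C_*(G,A;\Z G)$, whose Euler characteristic is zero. So it has a resolution by a square matrix. The augmentation is invertible because $H_1(G,A)=0$, and (F3) gives the last claim.
\end{proof}

\begin{lemma}\label{lem:full}
Let $A\leq C\leq G$, with $A$ and $G$ full, $A$ free, and $C$ finitely generated. If $H_1(C,A;k((G)))=0$ for some field $k$, then $C$ is full.
\end{lemma}

\begin{proof}
Let $k'$ be any field. By Lemma~\ref{lem:square}, $A\to G$ is an isomorphism on homology with coefficients in $k'((G))$. So $H_2(G;k'((G)))=0$, and $H_1(C;k'((G)))$ maps onto $H_1(G;k'((G)))$, which has dimension $b-1$. The module $k'((C))\otimes_{k'C}k'G$ embeds in $k'((G))$, and $H_2(G;-)$ is left exact by (F1). Shapiro's lemma gives $H_2(C;k'((C)))=0$. Therefore
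\[
\dim H_1(C;k'((G)))=-\chi(C)\quad\text{for every }k'.
\]
The hypothesis now gives $-\chi(C)=b-1$. Taking $k'=\FF_2$, we may apply (F2) to $C\leq G$. Thus $H_3(G,C;\FF_p)=0$ for every prime $p$. It follows that $H_2(C;\FF_p)=0$ and $\dim H_1(C;\FF_p)=b$. Since $H_1(C)$ maps onto $H_1(G)$, this map is an isomorphism.
\end{proof}

\begin{lemma}\label{lem:malnormal}
If $A\leq G$ are full, then $A$ is malnormal in $G$.
\end{lemma}

\begin{proof}
Suppose that a nontrivial element fixes two points of $G/A$, and let $Z\cong\Z$ be its centralizer in $G$. Then $Z$ has either two finite orbits, or a finite orbit of size $m>1$. So $Z$ fixes a nonzero vector of $T=T_{\FF_p}(G,A)$, for large $p$ in the first case and for $p\mid m$ in the second. Hence $H_1(Z;T)\neq0$. This means that the matrix of Lemma~\ref{lem:square} is not injective on vectors over $\FF_p[Z\backslash G]$.

A centralizer in a residually $p$ group is closed in the pro-$p$ topology. So $\FF_p[Z\backslash G]$ embeds in a product of modules on which $G$ acts through finite $p$-groups. The matrix is invertible on each of these, a contradiction.
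\end{proof}

\begin{lemma}\label{lem:length}
If $A\leq G$ are full, then chains of full subgroups between $A$ and $G$ have bounded length.
\end{lemma}

\begin{proof}
Apply (F4) to $C_*(G,A;\Q G)$. Write $U=K\rtimes\langle t\rangle$ with $K=\Ker\phi$, and order $U$ by comparing values of $\phi$ first. The Novikov ring $\mathcal N$ of $\phi$ and the skew Laurent polynomial ring $L=\Q((K))[t^{\pm1}]$ are then subrings of $\Q((U))$, and $\mathcal N\cap L=\Q U$.

For full subgroups $A\leq B\leq C\leq G$, put $E(C,B)=\Q G\otimes_{\Q C}T_\Q(C,B)$. Over $\Q U$ this is the cokernel of a square matrix, and we claim that the matrix is invertible over $\mathcal N$. It suffices to see that $\mathcal N\otimes E(C,B)=0$. For $C=G$ this holds because $E(G,B)$ is a quotient of $E(G,A)$. The general case follows from the exact sequence
\[
0\to E(C,B)\to E(G,B)\to E(G,C)\to0 .
\]
Consequently $L\otimes E(C,B)$ has finite dimension $d(C,B)$ over $\Q((K))$, and $d$ is additive along chains. If $d(C,B)=0$, then the inverse matrix has entries in $\mathcal N\cap L=\Q U$, so $B=C$. Every chain therefore has length at most $d(G,A)$.
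\end{proof}

\section{Torsion submodules and full subgroups}\label{sec:galois}

Fix a field $k$ and full subgroups $A\leq G$, where $A$ is free with basis $x_1,\dots,x_b$. Put $\D=k((G))$, and call a left $kG$-module $E$ \emph{torsion} if $\D\otimes_{kG}E=0$. For $A\leq C\leq G$, put
\[
E_C=\Ker\{k[G/A]\to k[G/C]\}\cong kG\otimes_{kC}T_k(C,A).
\]

\begin{theorem}\label{thm:galois}
The map $C\mapsto E_C$ is a bijection from the full subgroups between $A$ and $G$ to the finitely generated torsion submodules of $T_k(G,A)$.
\end{theorem}

\subsection{Fox derivatives}

Let $I_G$ be the augmentation ideal. By Lemma~\ref{lem:square}, the elements $x_j-1$ form a basis of $V=\D\otimes_{kG}I_G$. Identify $V$ with $\D^b$, and let $\partial g=(\partial_1g,\dots,\partial_bg)$ be the class of $g-1$. Then $\partial(gh)=\partial g+g\,\partial h$, so $g*w=\partial g+gw$ is an affine action of $G$ on $V$.

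\begin{lemma}\label{lem:stab}
The stabilizer $Z_w$ of any $w\in V$ is trivial or infinite cyclic.
\end{lemma}

\begin{proof}
An element $g\neq1$ has the unique fixed point $w_g=(1-g)^{-1}\partial g$. By (F1), it suffices to show that $w_g\neq w_h$ when $g$ and $h$ do not commute.

Let $p$ be the characteristic of $k$, or any prime if this is zero. The closure of $\langle g,h\rangle$ in the pro-$p$ completion of $G$ is not procyclic. So $g$ and $h$ lie in a subgroup $U$, open in the pro-$p$ topology, and are independent in $H_1(U;\FF_p)$. Also $H_2(U;\FF_p)=0$, because $\FF_p[U\backslash G]$ is an iterated extension of trivial modules. Let $\Theta$ be a wedge of two circles, mapped to $BU$ by $g$ and $h$. Then $H_2(BU,\Theta;\FF_p)=0$, and so $H_2(BU,\Theta;k)=0$. By (F3) and Shapiro's lemma,
\[
H_1(\Theta;k((U)))\to H_1(U;k((U)))\cong H_1(G;\D)\subset V
\]
is injective. The source is one-dimensional, and a generator maps to $w_g-w_h$.
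\end{proof}

Call a subgroup $H$ with $A\leq H\leq G$ \emph{closed} if $\partial h$ is supported on $H$ for all $h\in H$. For example, $A$ is closed. Suppose that $H$ is closed, and let $p=hH$ and $s$ be distinct points of $G/H$. Define $v_s(p)\in V$ to be the part of $\partial h$ supported on the coset $s$. This does not depend on $h$, since replacing $h$ by $hh'$ with $h'\in H$ adds $h\,\partial h'$, which is supported on $p$.

\begin{lemma}\label{lem:cut}
Let $H$ be closed, let $E\leq T_k(G,H)$ be a torsion submodule, and let $\nu=\sum\nu_pp\in E$. If $s\in G/H$ and $P$ is a level set of $v_s$ on $G/H-\{s\}$, then
\[
\sum_{p\in P}\nu_p(p-s)\in E.
\]
\end{lemma}

\begin{proof}
For a left $kG$-module $Q$, let $Q((G))$ be the space of series $\sum g\otimes q_g$ with well-ordered support, with the diagonal action. The substitution $g\otimes q\mapsto g\otimes g^{-1}q$ turns this action into left multiplication on $G$ alone. So it extends to an action of $\D$, and every homomorphism from a torsion module to $Q((G))$ is zero.

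Fix $j$, and write $(\partial_jh)_g$ for the coefficient of $g$ in $\partial_jh$. Define a $k$-linear map $\Psi\colon k[G/H]\to T_k(G,H)((G))$ by
\[
\Psi(hH)=\sum_g(\partial_jh)_g\;g\otimes(hH-gH).
\]
It is well defined because the terms with $g\in hH$ vanish. For $a\in G$, the product rule gives
\[
\Psi(ahH)=\partial_ja\otimes ahH-\sum_g(\partial_ja)_g\;g\otimes gH+a\,\Psi(hH).
\]
The middle term does not involve $h$. So for $\nu$ of augmentation zero,
\[
\Psi(a\nu)=\partial_ja\otimes a\nu+a\,\Psi(\nu).
\]
Put $Q=T_k(G,H)/E$. The last formula shows that $\Psi$ induces a $kG$-homomorphism $E\to Q((G))$, which must be zero. Thus every coefficient of $\Psi(\nu)$ lies in $E$.

For $g\in s$, taking the coefficient of $g$ is an operator on $T_k(G,H)$ which is diagonal in the basis $\{p-s\}_{p\neq s}$. Its eigenvalue on $p-s$ is the $(j,g)$ coefficient of $v_s(p)$. All these operators preserve $E$. A suitable polynomial in them takes $\nu$ to the required vector.
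\end{proof}

\subsection{The correspondence}

\begin{proof}[Proof of Theorem~\ref{thm:galois}]
If $C$ is full, then $E_C$ is finitely generated and torsion by Lemma~\ref{lem:square}, and it determines $C$. Conversely, let $E$ be a finitely generated torsion submodule. Put
\[
C=\{c\in G\mid cA-A\in E\}.
\]
This is a subgroup, and $E_C\leq E$. We will show that $C$ is full and that $\bar E=E/E_C$ is zero.

\smallskip\noindent\textbf{Step 1.} $C$ is closed.

Let $c\in C$, and suppose that $\partial c$ has a nonzero part on a coset $s\in G/A$ outside $C$. Then $v_s(cA)\neq0=v_s(A)$. Lemma~\ref{lem:cut}, applied to $cA-A$, gives $cA-s\in E$. This forces $s\subset C$, a contradiction.

\smallskip
Now regard $\bar E$ as a torsion submodule of $T_k(G,C)$. By the definition of $C$, it contains no difference of two distinct points. For $w\in V$, put
\[
\Omega_w=\{hC\in G/C\mid w-\partial h\text{ is supported on }hC\},\qquad
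\bar E_w=\bar E\cap k[\Omega_w].
\]
Note that $g\Omega_w=\Omega_{g*w}$.

\smallskip\noindent\textbf{Step 2.} The subspaces $\bar E_w$ span $\bar E$.

Let $0\neq\nu\in\bar E$, and induct on the size of its support. Suppose that some $v_s$ is not constant on $\supp\nu-\{s\}$. By Lemma~\ref{lem:cut}, $\nu$ is a sum of elements of $\bar E$, one for each level set. Each level set has at least two points, since $\bar E$ contains no differences. So every summand has smaller support than $\nu$, and induction applies.

Otherwise, for every $s$, the function $v_s$ takes a single value on $\supp\nu-\{s\}$. Let $w$ be the series whose part on each coset $s$ is this value. If $hC$ and $h'C$ are two points of $\supp\nu$, then the support of $w$ lies in the union of the supports of $\partial h$ and $\partial h'$. So $w\in V$, and $\supp\nu\subset\Omega_w$.

\smallskip\noindent\textbf{Step 3.} The sum of the $\bar E_w$ is direct.

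Join $w$ to $p$ when $p\in\Omega_w$. Every nonzero vector of $\bar E_w$ involves at least two points. So a nontrivial relation would give an embedded cycle $w_1,p_1,w_2,\dots,w_m,p_m,w_1$ in this bipartite graph. The differences $w_{i+1}-w_i$ are nonzero, are supported on the disjoint cosets $p_i$, and have sum zero. This is impossible.

\smallskip\noindent\textbf{Step 4.} Conclusion.

By Steps 2 and 3, $\bar E$ is a finite direct sum of induced modules $kG\otimes_{kZ_w}\bar E_w$, with each $\bar E_w$ finitely generated over $kZ_w$. Since $\bar E$ is torsion, Lemma~\ref{lem:stab} shows that if $\bar E_w\neq0$, then $Z_w\cong\Z$ and $\bar E_w$ is finite-dimensional. Hence $\bar E$ is finitely presented and $\Tor_1^{kG}(\D,\bar E)=0$. It follows that $E_C$ is finitely generated and torsion.

If $E_C$ is generated by the elements $c_iA-A$, then $C$ is generated by $A$ and the $c_i$. So $C$ is finitely generated, and it is full by Lemma~\ref{lem:full}. A nonzero vector of $\bar E_w$ would give two points of $G/C$ with finite $Z_w$-orbits, contrary to Lemma~\ref{lem:malnormal}. Therefore $\bar E=0$.
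\end{proof}

\begin{corollary}\label{cor:amalgam}
Let $B$ and $C$ be full subgroups containing a common free full subgroup $A$. Then $B\cap C$ and $\langle B,C\rangle$ are full, and
\[
\langle B,C\rangle=B*_{B\cap C}C .
\]
\end{corollary}

\begin{proof}
The group $G=\langle B,C\rangle$ is full, because $H_1(A)$ maps onto $H_1(G)$. The exact sequence
\[
0\to E_B\cap E_C\to E_B\oplus E_C\to T_k(G,A)\to0
\]
and Lemma~\ref{lem:square} show that $E_B\cap E_C$ is finitely generated and torsion. So it equals $E_D$ for a full subgroup $D$, which must be $B\cap C$. The graph with edges $G/D$ and vertices $G/B\sqcup G/C$ is connected, and its first homology over $k$ is $(E_B\cap E_C)/E_D=0$. Thus it is a tree.
\end{proof}

\section{Reduced homology cylinders}\label{sec:reduced}

We identify the fundamental group of a reduced cylinder with its image in $\bF$. A reduced cylinder is irreducible, and hence aspherical. Indeed, any closed connected summand is a homology sphere, and its perfect fundamental group must be trivial.

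\begin{theorem}\label{thm:reduced}
Every element of $\A$ is represented by a reduced cylinder $N$, which is unique up to marking-preserving homeomorphism. The group $\pi_1N$ is the smallest full subgroup containing the image of $\rho_N$.
\end{theorem}

Fix a homology cylinder $M$ and put $\rho=\rho_M$. By Lemma~\ref{lem:length} and Corollary~\ref{cor:amalgam}, there is a smallest full subgroup $G$ containing the image of $\rho$. Choose a finite classifying space $B\supset S$ for $G$ so that the inclusion induces $\rho$. Let $\Sigma_\pm\subset S$ be the two ends, and let $F_\pm\leq G$ be their fundamental groups. These are free and full. Since $H_2(G)=H_3(G)=0$, there is a unique class $[B]\in H_3(B,S)$ with boundary $[S]$.

\subsection{Poincar\'e duality}

\begin{proposition}\label{prop:PD}
The pair $(B,S)$ is a Poincar\'e pair with fundamental class $[B]$.
\end{proposition}

\begin{proof}
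By Lemma~\ref{lem:square}, the homology of $(B,\Sigma_\pm)$ with $\Z G$ coefficients is $T_\Z(G,F_\pm)$, in degree one. The cohomology is concentrated in degree two, where it is presented by the adjoint matrix. By duality for surfaces and the five lemma, it suffices to show that cap product with $[B]$ gives isomorphisms
\[
\kappa_\pm\colon H^2(B,\Sigma_\mp;\Z G)\to H_1(B,\Sigma_\pm;\Z G).
\]
Over a field $k$, the image of $\kappa_+$ is finitely generated and torsion. So it is $E_C$ for a full subgroup $C\geq F_+$, by Theorem~\ref{thm:galois}. Up to sign, the composite of $\kappa_+$ with the coboundary from $H^1(\Sigma_-;kG)$ is
\[
H^1(\Sigma_-;kG)\cong H_1(\Sigma_-,\partial\Sigma_-;kG)\cong H_1(S,\Sigma_+;kG)\to H_1(B,\Sigma_+;kG).
\]
Its image contains $\rho(\gamma)F_+-F_+$ for every $\gamma\in\pi_1S$. So $C$ contains the image of $\rho$, and $C=G$. Thus $\kappa_+$ is onto over every field. Its integral cokernel is then a finitely generated $\Z G$-module which is divisible and torsion as an abelian group, so it is zero. Likewise $\kappa_-$ is onto.

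Up to sign, $\kappa_+=\Ext^1_{\Z G}(\kappa_-,\Z G)$. The kernel of $\kappa_-$ vanishes after tensoring with $\Q((G))$, so it has no nonzero map to $\Z G$. Hence $\kappa_+$ is injective, and similarly so is $\kappa_-$.
\end{proof}

\subsection{Realization by a 3-manifold}

\begin{proposition}\label{prop:realize}
There are a compact 3-manifold $N$ with boundary $S$ and a homotopy equivalence $N\to B$ which is the identity on $S$.
\end{proposition}

\begin{proof}
Thicken the sutures, and let $Z$ be the double of $B$ along $\Sigma_+\sqcup\Sigma_-$. The sutures double to a union $\partial Z$ of $\pi_1$-injective tori. Let $\widehat Z$ be the double of $Z$ along $\partial Z$. It is a finite aspherical complex, and it satisfies Poincar\'e duality by Proposition~\ref{prop:PD} and \cite[Theorem~2.1]{Wall}. So $\Pi=\pi_1\widehat Z$ is a Poincar\'e duality group of dimension three.

\smallskip\noindent\textbf{Step 1.} $\Pi$ is the group of a closed aspherical 3-manifold.

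Apply (F4) to $C_*(B,\Sigma_+;\Q G)\oplus C_*(B,\Sigma_-;\Q G)$, obtaining $U$ and $\phi$. Let $Z'$ be the cover of $Z$ pulled back from $U$ by the folding map $Z\to B$, and pull $\phi$ back to $Z'$. Let $R\subset Z'$ be the preimage of $\Sigma_+$, and let $\theta\in H^1(Z')$ be its dual class.

Cutting $Z'$ along $R$ gives two copies of the cover of $B$, glued along the preimage of $\Sigma_-$. By excision, the two inclusions $j_0,j_1$ of $R$ into this space are chain homotopy equivalences over its Novikov rings for $\pm\phi$. The chain complex of $Z'$ is the mapping cone of $j_0-j_1\tau$, where $\tau$ is a diagonal matrix of group elements on which $\theta=1$.

Put $\psi=\phi+m\theta$, and let $j$ be a homotopy inverse of $j_0$ over the Novikov ring of $\phi$. On the supports of the entries of $j$, the class $\theta$ vanishes and $\phi$ is bounded below. So for large $m$, the entries of $jj_1\tau$ are supported in $\{\psi>0\}$. Then
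\[
j(j_0-j_1\tau)\simeq1-jj_1\tau ,
\]
and the right side is invertible over the Novikov ring of $\psi$. Thus $Z'$ is acyclic over this ring. Exchanging the roles of $j_0$ and $j_1$ gives the same conclusion for $-\psi$.

For large $m$, the class $\psi$ is nonzero on every boundary torus of $Z'$, so these tori are acyclic too. By the Mayer--Vietoris sequence, the double of $Z'$ is acyclic over both Novikov rings. Its fundamental group $\Pi'$ has finite index in $\Pi$. By Sikorav's theorem \cite[Section~3]{Kie}, $\Ker\psi\leq\Pi'$ is finitely generated. It is therefore a Poincar\'e duality group of dimension two \cite{HK}, and so a surface group \cite{EL}. Hence $\Pi'$ is the group of a surface bundle over the circle. A torsion-free group which is virtually the group of a closed irreducible 3-manifold is itself such a group \cite[Theorem~5.1]{GMW}. This completes Step~1.

\smallskip\noindent\textbf{Step 2.} Cutting out $N$.

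Splittings of a closed aspherical 3-manifold group over closed surface groups are induced by embedded surfaces \cite{Feu,FG}. Applying this to the tori $\partial Z$ gives a compact irreducible 3-manifold $Q$ and a homotopy equivalence $f\colon Q\to Z$ which restricts to a homeomorphism $\partial Q\to\partial Z$.

Homotope $f$ relative to the boundary so that the preimages of $\Sigma_\pm$ are incompressible surfaces without sphere components \cite[Lemma~6.5]{Hem}. No component is closed, because its fundamental group injects into a free group. So each component maps with degree one to $\Sigma_+$ or $\Sigma_-$, and contains the preimage of its whole boundary. Hence each of the two preimages is connected, and maps by an isomorphism on $\pi_1$. We may assume that it maps homeomorphically.

Now $f$ induces a morphism of graphs of groups which is an isomorphism on the underlying graphs, on the edge groups, and on the fundamental groups. So it is an isomorphism on the vertex groups, and we take $N=f^{-1}(B)$.
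\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:reduced}]
Since $G$ is full and $H_2(G)=0$, the manifold $N$ of Proposition~\ref{prop:realize} is a reduced homology cylinder with $\rho_N=\rho$. By \eqref{eq:rho}, it represents the class of $M$.

Let $N'$ be any reduced representative, so that $G\leq\pi_1N'$. The surface $S$ lifts to a boundary component of the cover of $N'$ with group $G$. The lift is null-homologous, since $H_2(G)=0$. So the cover is compact and has no other boundary, which means that it has degree one. Therefore $\pi_1N'=G$, and there is a homotopy equivalence $N'\to N$ which is the identity on $S$. By Waldhausen's theorem \cite[Theorem~13.6]{Hem}, it is homotopic to a homeomorphism relative to $S$.
\end{proof}

\section{Prime cylinders and the cube complex}\label{sec:cube}

Our vertices are the cosets in $\A/\M$, and $o=\M$ is the base vertex. For $u=a\M$ and $v=a'\M$, let $N_{uv}$ be the reduced representative of $a^{-1}a'$, and put
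\[
F_u=\eta(a)F,\qquad G_{uv}=\eta(a)(\pi_1N_{uv}).
\]
Changing $a$ or $a'$ within its coset changes only the markings. So each vertex $u$ carries a surface $\Sigma_u$ with $\pi_1\Sigma_u=F_u$, and the elements of the coset $u$ are its markings up to isotopy. We regard $N_{uv}$ as a cobordism from $\Sigma_u$ to $\Sigma_v$ with group $G_{uv}=G_{vu}$. Since $N_{uv}\cup N_{vw}$ and $N_{uw}$ agree in $\A$, Theorem~\ref{thm:reduced} gives
\begin{equation}\label{eq:triangle}
G_{uw}\leq\langle G_{uv},G_{vw}\rangle .
\end{equation}

\subsection{Stacking and cancellation}

\begin{lemma}\label{lem:vertices}
Let $u$, $v$ and $w$ be vertices.
\begin{enumerate}
\item If $G_{uv}=G_{uw}$, then $v=w$.
\item Every full subgroup $C$ with $F_u\leq C\leq G_{uv}$ equals $G_{ux}$ for some vertex $x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $G=G_{uv}$, and choose a homotopy equivalence $f\colon N_{uv}\to N_{uw}$ which induces the identity on $G$ and is the identity on $\Sigma_u$. By Poincar\'e duality in the two manifolds,
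\[
T_\Z(G,F_w)\cong H^2(G,F_u;\Z G)\cong T_\Z(G,F_v).
\]
By Lemma~\ref{lem:malnormal}, $F_v$ acts freely on $G/F_v-\{F_v\}$. So $T=T_\Z(G,F_w)$ is a free $\Z F_v$-module.

Pass to universal covers. Each boundary line of $\widetilde\Sigma_v$ is sent by $f$ into a lift of $\Sigma_w$, and this defines an equivariant function $\pi_0(\partial\widetilde\Sigma_v)\to G/F_w\subset\Z[G/F_w]$. Its augmentation is constant. So the obstruction to its being constant comes from
\[
H^1(\Sigma_v,\partial\Sigma_v;T)\cong H_1(\Sigma_v;T)=0 .
\]
Thus all these lines go to one lift of $\Sigma_w$. By asphericity, $f|\Sigma_v$ is homotopic relative to the boundary to a map into $\Sigma_w$. This map is $\pi_1$-injective and is the identity on the boundary, so it is homotopic to a homeomorphism. After a change of marking, $N_{uv}$ and $N_{uw}$ therefore have the same $\rho$, and $v=w$.

(2) The surface $\Sigma_u$ lifts to the cover of $N_{uv}$ with group $C$. Take an irreducible compact core $N$ which meets the boundary of the cover in this lift \cite{McC}. Since $C$ is full, $H_*(N,\Sigma_u)=0$. By duality, the rest of $\partial N$ is also homology equivalent to $N$, so it is another copy of $\Sigma$. Hence $N$ is a reduced cylinder with group $C$.
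\end{proof}

Call $v$ and $w$ \emph{adjacent} if $v\neq w$ and no full subgroup lies strictly between $F_v$ and $G=G_{vw}$. This relation is symmetric. Indeed, duality gives
\[
T_\Q(G,F_w)\cong\Ext^1_{\Q G}(T_\Q(G,F_v),\Q G).
\]
If a full subgroup $C$ lies strictly between $F_v$ and $G$, then by Lemma~\ref{lem:square}, $\Ext^1(T_\Q(G,C),\Q G)$ is a proper nonzero finitely generated torsion submodule of the right side. Theorem~\ref{thm:galois} then gives a full subgroup strictly between $F_w$ and $G$.

\begin{lemma}\label{lem:dichotomy}
Let $v$ and $w$ be adjacent, and let $u$ be any vertex. Exactly one of $G_{uv}$ and $G_{uw}$ contains $G_{vw}$. If it is $G_{uw}$, then $N_{uw}=N_{uv}\cup N_{vw}$ and $G_{uv}\subsetneq G_{uw}$.
\end{lemma}

\begin{proof}
If both contained $G_{vw}$, then they would be equal by \eqref{eq:triangle}, contrary to Lemma~\ref{lem:vertices}. Suppose that $G_{uv}$ does not contain it. The group $G_{uv}\cap G_{vw}$ is full, so it equals $F_v$. By Corollary~\ref{cor:amalgam}, $\pi_1(N_{uv}\cup N_{vw})$ injects into $\bF$. So this cylinder is reduced, and it is $N_{uw}$.
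\end{proof}

A reduced cylinder $N_{vw}$ is prime if and only if $v$ and $w$ are adjacent. A nontrivial factorization gives an intermediate full subgroup. Conversely, a minimal intermediate full subgroup gives a nontrivial factorization, by Lemmas~\ref{lem:vertices} and~\ref{lem:dichotomy}.

\subsection{Supports}

\begin{lemma}\label{lem:guts}
A prime cylinder $N=N_{vw}$ has a decomposition $N=Y\cup(W\times I)$, canonical up to isotopy. Here $W\times I$ is a product joining the ends and containing a collar of the sutures, and $Y$ is a homology cylinder over a connected essential subsurface $P\subset\Sigma_v$ with $\chi(P)<0$. Moreover:
\begin{enumerate}
\item A loop in $\Sigma_v$ which is freely homotopic in $N$ into $\Sigma_w$ is homotopic in $\Sigma_v$ into $W$.
\item The complement of the sutures in $Y$ has a finite volume hyperbolic metric with geodesic boundary. Every self-homeomorphism of $Y$ preserving the union of the sutures is isotopic, through such maps, to an isometry.
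\end{enumerate}
\end{lemma}

We call $P$ the \emph{support} of $N$ and $Y$ its \emph{guts}.

\begin{proof}
Consider the characteristic submanifold of the pair $(N,\Sigma_v\sqcup\Sigma_w)$ \cite{JS,Joh}. There is no essential torus, by (F1). By Lemma~\ref{lem:malnormal}, no essential annulus has both boundary circles on one end, and no element of $F_v$ or $F_w$ has a root outside that subgroup. So the characteristic submanifold is a product $W\times I$ joining the ends, and (1) is its enclosing property.

By excision, each complementary piece is a homology cylinder over a connected essential subsurface, and we may assume that no piece is a product. The subsurface is not an annulus, since a residually nilpotent group with $H_1=\Z$ is cyclic. If there were two or more pieces, then sliding one below the others would factor $N$ nontrivially. So there is exactly one piece $Y$. Every essential annulus in $Y$ is parallel to a suture. Hence the double of $Y$ along its ends is hyperbolic, by Thurston's theorem, and (2) follows from the rigidity theorems of Mostow--Prasad and Waldhausen.
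\end{proof}

Since $\chi(P)<0$, the support contains a loop which is not homotopic into $W$. We call such a loop \emph{nonperipheral}.

\begin{lemma}\label{lem:disjoint}
Let $w_1\neq w_2$ be adjacent to $v$, and suppose that $G_{vw_1},G_{vw_2}\leq G_{vu}$ for some vertex $u$. Then the supports $P_1,P_2\subset\Sigma_v$ of $N_{vw_1}$ and $N_{vw_2}$ are disjoint up to isotopy.
\end{lemma}

\begin{proof}
Put $N=N_{vu}$. We begin with a homological remark. Let $R\subset N$ be a connected surface with one boundary circle in each suture, dividing $N$ into parts $N'$ and $N''$, each containing one end. The maps from $H_1(N')$ and $H_1(N'')$ to $H_1(N)$ are split surjective; let $K'$ and $K''$ be their kernels. The Mayer--Vietoris sequence gives $H_2(N')=H_2(N'')=0$ and
\[
H_1(R)\cong H_1(N)\oplus K'\oplus K''.
\]
So $\chi(R)\leq\chi(\Sigma)$, and in the case of equality both parts are homology cylinders.

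By Lemma~\ref{lem:dichotomy}, $N$ contains a copy $N_i$ of $N_{vw_i}$, lying between $\Sigma_v$ and an incompressible surface $R_i$. Isotope $R_1$ and $R_2$ so that their boundaries are disjoint and they meet transversely in essential circles. Let $R$ and $R'$ be the frontiers of $N_1\cap N_2$ and $N_1\cup N_2$. Then
\[
\chi(R)+\chi(R')=2\chi(\Sigma),
\]
and every component of $R$ and $R'$ has $\chi\leq0$. No nonempty proper subset of the sutures has sum zero in $H_1(N;\Z/2)$. So each of $R$ and $R'$ has just one component with boundary, and this component separates the ends because $H_2(N;\Z/2)=0$. By the remark, the component $R_0$ of $R$ with boundary cuts off a homology cylinder $N_0$ containing $\Sigma_v$.

The cylinder $N_0$ is reduced, and its boundary lies in $N_1\cap N_2$. The groups $G_{vw_1}$ and $G_{vw_2}$ are distinct and minimal, so their intersection is $F_v$. Theorem~\ref{thm:reduced} gives $\pi_1N_0=F_v$, so $N_0$ is a product by Lemma~\ref{lem:vertices}.

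Use this product to identify $R_0$ with $\Sigma_v$. Then $\Sigma_v$ is divided along essential circles into the subsurfaces $U_i=R_0\cap R_i$. Since $\partial N_0\subset N_i$ and $\pi_1N_i\to\pi_1N$ is injective, every loop of $U_i\subset\Sigma_v$ is freely homotopic in $N_i$ into $R_i$. By Lemma~\ref{lem:guts}(1), it can be homotoped off $P_i$. In particular the dividing circles can be isotoped off $P_1$ and $P_2$. Thus, up to isotopy, each $P_i$ lies in $U_1$ or in $U_2$. It cannot lie in $U_i$, because it contains a nonperipheral loop. So $P_1\subset U_2$ and $P_2\subset U_1$.
\end{proof}

\subsection{The cube complex}

Join adjacent vertices by edges. Let $e_1,\dots,e_d$ be edges at $v$ whose supports $P_1,\dots,P_d$ are pairwise disjoint up to isotopy. We may take the supports to be disjoint simultaneously. For $J\subset\{1,\dots,d\}$, form $N_J$ from $\Sigma_v\times I$ by replacing $P_j\times I$ with the guts $Y_j$ of $e_j$, for each $j\in J$. This cobordism leads from $v$ to a vertex $v_J$. For $j\notin J$, the cobordism $N_{J\cup\{j\}}$ is $N_J$ followed by a copy of the prime cylinder of $e_j$. So $v_J$ and $v_{J\cup\{j\}}$ are adjacent.

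Each $N_J$ is reduced. Suppose inductively that this holds for $J$ but fails for $J\cup\{j\}$. By Lemma~\ref{lem:dichotomy}, $N_J$ ends with the inverse of the prime cylinder just mentioned. A nonperipheral loop in $P_j\subset\Sigma_{v_J}$ is homotopic in $N_J$ into $\Sigma_v$, and hence is homotopic across this last factor. This contradicts Lemma~\ref{lem:guts}(1).

In particular $v_J\neq v$ for $J\neq\emptyset$. Starting the construction at another corner $v_J$ gives the same vertices and edges, since $Y_j$ and $-Y_j$ cancel in $\A$. So the $2^d$ vertices are distinct, and we attach a $d$-cube along them. Let $X$ be the resulting cube complex. The group $\A$ acts on $X$.

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Supports have negative Euler characteristic, so $\dim X\leq-\chi(\Sigma)=2g+n-2$. By construction, the link of a vertex is a flag simplicial complex. By Gromov's criterion \cite[Chapter~II.5]{BH}, $X$ is CAT(0) once we show that it is connected and simply connected.

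Define the \emph{height} of $v$ to be the greatest length of a chain of full subgroups from $F_o$ to $G_{ov}$. It is finite by Lemma~\ref{lem:length}, and it is zero only for $v=o$. By Lemma~\ref{lem:dichotomy}, adjacent vertices $v$ and $w$ have different heights, and $w$ is the lower one exactly when $G_{vw}\leq G_{ov}$. If $v\neq o$, choose a minimal full subgroup $C$ with $F_v\subsetneq C\leq G_{ov}$. By Lemma~\ref{lem:vertices}, it defines a lower neighbor of $v$. So $X$ is connected.

Take a nonconstant edge loop, and let $v$ be a vertex of greatest height on it. Its neighbors $w_1,w_2$ on the loop are lower. If $w_1=w_2$, remove the backtrack. Otherwise the two edges span a square, by Lemma~\ref{lem:disjoint}. Its fourth vertex $x$ satisfies
\[
G_{vx}\leq\langle G_{vw_1},G_{vw_2}\rangle\leq G_{ov}.
\]
So $G_{ox}\subsetneq G_{ov}$, by \eqref{eq:triangle} and Lemma~\ref{lem:vertices}, and $x$ is lower than $v$. Push the loop across the square. Either move reduces the greatest height, or the number of times it is attained. Thus $X$ is simply connected.

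Finally, a word in $\M$ and the prime cylinders traces an edge path from $o$, and every such path arises in this way. Two words with the same path and the same value in $\A$ differ only in the markings of the intermediate surfaces. So they are equal modulo (R1) and the relations of $\M$. Backtracks are accounted for by (R2), and every square can be marked so that it reads (R3). Since $X$ is simply connected, these relations suffice. They clearly hold in $\A$.
\end{proof}

\section{Retractions onto mapping class groups}\label{sec:retract}

To construct $r$, we replace the guts of every prime cylinder by a product. The level structure lets us make these choices consistently.

\subsection{Fillings and labels}

A \emph{filling} of a homology cylinder $Y$ is a product sutured manifold $Y^\flat$, with an identification $\partial Y^\flat=\partial Y$ respecting sutures, such that $H_1(\partial Y)\to H_1(Y)$ and $H_1(\partial Y)\to H_1(Y^\flat)$ have the same kernel.

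\begin{lemma}\label{lem:filling}
Every homology cylinder $Y$ over a surface $P$ with nonempty boundary has a filling. In particular, $\M\cdot\H(2)=\H$.
\end{lemma}

\begin{proof}
Attach to $\partial P$ a connected planar surface with one further boundary circle, obtaining $P'$. Extended by the identity, $Y$ induces a symplectic automorphism of $H_1(P')$ which fixes the classes $c_j$ of the components of $\partial P$. This automorphism determines the kernel in question, because $H_1(P)\to H_1(P')$ is injective and $H_1(P')\to H_1(P,\partial P)$ is surjective.

Let $a_i,b_i$ be a symplectic basis for the handles of $P$. The stabilizer of the $c_j$ in the symplectic group is generated by the symplectic group of the $a_i,b_i$ and the transvections along $c_j$, $c_j+c_{j'}$, $a_i+c_j$ and $b_i+c_j$. All of these are induced by mapping classes of $P$. A mapping class inducing the same automorphism as $Y$ gives a filling.
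\end{proof}

Fix $\ell\geq3$ and put $H=H_1(F;\Z/\ell)$. Let $e$ be an edge of $X$, with support $P$ and guts $Y$. Orient the sutures of $Y$ as the boundary of $P$; both endpoints of $e$ give the same orientations. We \emph{label} $Y$ with the following data:
\begin{enumerate}
\item the homomorphism $H_1(Y)\to H$ induced by $\pi_1Y\leq\bF$;
\item for each suture $c$, the image of $H_1(W_c)$ in $H$ and the set of components of $\partial\Sigma$ lying in $W_c$, where $W_c$ is the component of $W$ adjacent to $c$.
\end{enumerate}
An \emph{isomorphism} of labelled guts is a homeomorphism which respects the oriented sutures and the labels. It is allowed to exchange the two ends.

The group $\A\lv\ell$ preserves labels. Opposite edges of a square also have the same labelled guts. Indeed, passing from one edge to the other replaces a subsurface of some $W_c$ by the other end of a homology cylinder, which does not change the labels.

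\begin{lemma}\label{lem:rigid}
Every automorphism $s$ of labelled guts $Y$ is isotopic to the identity. In particular, it does not exchange the ends.
\end{lemma}

\begin{proof}
We first show that $s$ cannot take a suture $c$ to another suture $c'$.
\begin{itemize}
\item If $W_c=W_{c'}$, some closed curve has intersection number $2$ with $c-c'$. So $[c]\neq[c']$ in $H$.
\item If $W_c\neq W_{c'}$ and $W_c$ contains a component of $\partial\Sigma$, then the second labels differ.
\item If $W_c\neq W_{c'}$ and $W_c$ is adjacent to another suture, some closed curve crosses $c$ once and misses $c'$. Again $[c]\neq[c']$.
\item Otherwise $\partial W_c=c$, and $W_c$ has positive genus. Its homology is orthogonal to that of $W_{c'}$ but not to itself, so the second labels differ.
\end{itemize}
Thus $s$ acts trivially on the subgroup $L\leq H_1(Y)$ spanned by the sutures.

By Lemma~\ref{lem:guts}(2), we may assume that $s$ is an isometry, and so has finite order. The kernel of $H_1(P;\Z/\ell)\to H$ lies in the radical of the intersection form, which is the image of $L$. So $s$ acts trivially modulo $\ell$ on the free abelian group $H_1(Y)/L$. By Minkowski's lemma it acts trivially on $H_1(Y)/L$. It is then unipotent of finite order on $H_1(Y)$, and hence trivial there.

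The Lefschetz number of $s$ is therefore $\chi(P)\neq0$, and $s$ has a fixed point. It induces a finite order automorphism of $\pi_1Y$ which is trivial on $H_1$. The group $\pi_1Y$ is residually nilpotent and has the lower central quotients of a free group, so this automorphism is the identity. A lift of $s$ then commutes with the Kleinian group $\pi_1Y$ and fixes its limit set pointwise. The limit set does not lie in a circle, so $s$ is the identity.
\end{proof}

\subsection{The retraction and its kernel}

\begin{proof}[Proof of Theorem~\ref{thm:retract}]
Choose one filling for each isomorphism class of labelled guts. By Lemma~\ref{lem:rigid}, this gives a well-defined filling $Y^\flat$ for the guts $Y$ of every unoriented edge $e$. Replacing $Y$ by $Y^\flat$ turns the prime cylinder of $e$ into a product cobordism between the surfaces at the endpoints of $e$. This assignment is $\A\lv\ell$-equivariant, and reversing $e$ inverts the cobordism.

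Consider the two paths between opposite corners of a square. Both give the product obtained from $N_{\{1,2\}}$ by replacing $Y_1$ and $Y_2$ with their fillings. Since $X$ is simply connected, stacking along paths defines a product cobordism $N^\flat_{uv}$ from $\Sigma_u$ to $\Sigma_v$ for all vertices $u$ and $v$. These cobordisms are equivariant and satisfy
\[
N^\flat_{uw}=N^\flat_{uv}\cup N^\flat_{vw}.
\]
For $a\in\A\lv\ell$, let $r(a)\in\M$ be $N^\flat_{o,ao}$, with its ends marked by $1$ and $a$. Then $r$ is a homomorphism, and it is the identity on $\M\lv\ell$. By the Mayer--Vietoris sequence, filling does not change the kernel on the first homology of the boundary. So $r(a)\equiv a$ modulo $\H(2)$, and in particular $r(a)\in\M\lv\ell$.

Let $K$ be the kernel of $r$ in $\A\lv\ell$. Since $\A=\A\lv\ell\cdot\M$ by Lemma~\ref{lem:filling}, $K$ acts simply transitively on the vertices of $X$. It inverts no edge, by Lemma~\ref{lem:rigid}. For an edge $e$ at $o$, let $s_e\in K$ be the element which takes $o$ to the other endpoint. It is the prime cylinder of $e$, with the second marking given by the filling. So $s_e$ is trivial outside its support, and $s_e^{-1}$ has the same support. If $e$ and $e'$ have disjoint supports, then the square they span reads the commutator of $s_e$ and $s_{e'}$.

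Thus the 2-skeleton of $X$ is the Cayley complex of the standard presentation of $A_\Lambda$, taken over the group $K$. It is simply connected, so $K\cong A_\Lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
(1) Take $\Sigma=\Sigma_{0,m+1}$, so that $\H\lv3=\H$. Taking the exterior with the zero framing maps either string link concordance group to $\H$. Compose this with $r$, and forget the framing. The result is the identity on pure braids.

(2) Since $r(M)\equiv M$ modulo $\H(2)$, the map $r$ takes homologically trivial cylinders into the Torelli group.

(3) It is equivalent to show that $H_*(\M;\Q)\to H_*(\H;\Q)$ is injective. By Lemma~\ref{lem:filling}, $\M/\M\lv3=\H/\H\lv3$, so the transfers to the level three subgroups commute with the inclusions. The transfer is injective, and $H_*(\M\lv3;\Q)\to H_*(\H\lv3;\Q)$ is injective by Theorem~\ref{thm:retract}.

(4) The group $A_\Lambda$ acts freely on the finite-dimensional contractible complex $X$, and $\M$ has finite cohomological dimension.

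(5) In a pair of pants no two supports are disjoint, so $A_\Lambda$ is free. The pure braid group on two strands is infinite cyclic. It is central, because its generator is a product of boundary twists. The group in question is therefore the direct product of $\Z$ with a subgroup of $A_\Lambda$.
\end{proof}

\begin{thebibliography}{IIKM26}

\bibitem[Ago08]{Ag} I. Agol, \emph{Criteria for virtual fibering}, J. Topol. 1 (2008), 269--284.

\bibitem[BBK15]{BBK} R. Blair, J. Burke, and R. Koytcheff, \emph{A prime decomposition theorem for the 2-string link monoid}, J. Knot Theory Ramifications 24 (2015), 1550005.

\bibitem[BH99]{BH} M. R. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem[CFK11]{CFK} J. C. Cha, S. Friedl, and T. Kim, \emph{The cobordism group of homology cylinders}, Compos. Math. 147 (2011), 914--942.

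\bibitem[EL83]{EL} B. Eckmann and P. Linnell, \emph{Poincar\'e duality groups of dimension two, II}, Comment. Math. Helv. 58 (1983), 111--114.

\bibitem[Feu72]{Feu} C. D. Feustel, \emph{A splitting theorem for closed orientable 3-manifolds}, Topology 11 (1972), 151--158.

\bibitem[FG73]{FG} C. D. Feustel and R. J. Gregorac, \emph{On realizing HNN groups in 3-manifolds}, Pacific J. Math. 46 (1973), 381--387.

\bibitem[GL05]{GL} S. Garoufalidis and J. Levine, \emph{Tree-level invariants of three-manifolds, Massey products and the Johnson homomorphism}, Proc. Sympos. Pure Math. 73 (2005), 173--203.

\bibitem[GMW12]{GMW} D. Groves, J. F. Manning, and H. Wilton, \emph{Recognizing geometric 3-manifold groups using the word problem}, \texttt{arXiv:1210.2101}.

\bibitem[Hem76]{Hem} J. Hempel, \emph{3-Manifolds}, Ann. of Math. Stud. 86, Princeton University Press, 1976.

\bibitem[HK07]{HK} J. A. Hillman and D. H. Kochloukova, \emph{Finiteness conditions and $PD_r$-group covers of $PD_n$-complexes}, Math. Z. 256 (2007), 45--56.

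\bibitem[HL98]{HL} N. Habegger and X.-S. Lin, \emph{On link concordance and Milnor's $\bar\mu$ invariants}, Bull. London Math. Soc. 30 (1998), 419--428.

\bibitem[IIKM26]{IIKM} V. Ionin, S. O. Ivanov, A. Kuzminskiy, and R. Mikhailov, \emph{Pronilpotent completions of groups and concordance theory}, \texttt{arXiv:2612.34007}.

\bibitem[Jai21]{JZ} A. Jaikin-Zapirain, \emph{The universality of Hughes-free division rings}, Selecta Math. (N.S.) 27 (2021), Article 74.

\bibitem[Joh79]{Joh} K. Johannson, \emph{Homotopy equivalences of 3-manifolds with boundaries}, Lecture Notes in Math. 761, Springer, 1979.

\bibitem[JS79]{JS} W. Jaco and P. B. Shalen, \emph{Seifert fibered spaces in 3-manifolds}, Mem. Amer. Math. Soc. 21 (1979), no.~220.

\bibitem[Kie20]{Kie} D. Kielak, \emph{Residually finite rationally solvable groups and virtual fibring}, J. Amer. Math. Soc. 33 (2020), 451--486.

\bibitem[KLW01]{KLW} P. Kirk, C. Livingston, and Z. Wang, \emph{The Gassner representation for string links}, Commun. Contemp. Math. 3 (2001), 87--136.

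\bibitem[Kuz20]{Kuz} M. Kuzbary, \emph{A note on pure braids and link concordance}, \texttt{arXiv:2009.04641}.

\bibitem[LD92]{LD} J.-Y. Le Dimet, \emph{Enlacements d'intervalles et repr\'esentation de Gassner}, Comment. Math. Helv. 67 (1992), 306--315.

\bibitem[Lev01]{Lev} J. Levine, \emph{Homology cylinders: an enlargement of the mapping class group}, Algebr. Geom. Topol. 1 (2001), 243--270.

\bibitem[McC86]{McC} D. McCullough, \emph{Compact submanifolds of 3-manifolds with boundary}, Quart. J. Math. Oxford (2) 37 (1986), 299--307.

\bibitem[Mor08]{Mor} S. Morita, \emph{Symplectic automorphism groups of nilpotent quotients of fundamental groups of surfaces}, Adv. Stud. Pure Math. 52 (2008), 443--468.

\bibitem[MS16]{MS} G. Massuyeau and T. Sakasai, \emph{Morita's trace maps on the group of homology cobordisms}, \texttt{arXiv:1606.08244}.

\bibitem[Orr89]{Orr} K. E. Orr, \emph{Homotopy invariants of links}, Invent. Math. 95 (1989), 379--394.

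\bibitem[Sak06]{Sak} T. Sakasai, \emph{Homology cylinders and the acyclic closure of a free group}, Algebr. Geom. Topol. 6 (2006), 603--631.

\bibitem[She06]{Sh} D. Sheiham, \emph{Invariants of boundary link cobordism II. The Blanchfield--Duval form}, London Math. Soc. Lecture Note Ser. 330 (2006), 143--219.

\bibitem[Son15]{Song} M. Song, \emph{Invariants and structures of the homology cobordism group of homology cylinders}, \texttt{arXiv:1505.04561}.

\bibitem[Son20]{Song2} M. Song, \emph{Homology cobordism group of homology cylinders and invariants related to lower central series}, \texttt{arXiv:2012.13165}.

\bibitem[Sta65]{St} J. Stallings, \emph{Homology and central series of groups}, J. Algebra 2 (1965), 170--181.

\bibitem[TI26]{TI} A. Tursunbaev and E. Ignatev, \emph{The strong parafree conjecture and the Baumslag--Mikhailov problem}, \texttt{arXiv:2612.22867}.

\bibitem[Wal67]{Wall} C. T. C. Wall, \emph{Poincar\'e complexes: I}, Ann. of Math. (2) 86 (1967), 213--245.

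\end{thebibliography}
\end{document}
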